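\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\V}{{\mathbb V}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fI}{{\mathfrak I}}
\newcommand{\tr}{\operatorname{tr}}

\title[Upper Bound of the Supersingular Locus]{An Absolute Upper Bound for
the Dimension of the Locus of Supersingular Curves in Large Characteristic}
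\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that there is an absolute constant $c_0$ such that, for every genus
$g$ and every sufficiently large prime $p$, the supersingular locus of
$\sM_g$ in characteristic $p$ has dimension at most $c_0$. The same bound
holds for every family of smooth curves whose Jacobian is constant up to
isogeny. We deduce it from an inequality in characteristic zero between the
number of moduli of a family of curves and the dimension of the Hermitian
domain of its monodromy group.
\end{abstract}
\maketitle

\section{Introduction}
Let $f:X\to Y$ be a family of smooth projective curves of genus $g\geq 2$.
Over the complex numbers, $f$ is isotrivial as soon as its Jacobian is
isogenous to a constant Abelian variety. In characteristic $p$ this fails, as
the supersingular curves of genus two of Moret-Bailly \cite{Mo} show. The
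same example obstructs the classical Arakelov inequality for Abelian
varieties. Lu, Sheng and Zuo \cite{LSZ} proved a substitute for families of
curves, and used it to bound the number of $p$-rank zero fibers of a
one-parameter family whose generic fiber has positive $p$-rank.

The complementary problem is to decide how large a family can be when all of
its fibers are special. For $p$-rank zero the answer is $2g-3$, by Faber and
van der Geer \cite{FG}. For supersingular curves it is a question of Oort
(\cite{O3}, Remark 6.3). The supersingular locus of $\sA_g$ has dimension
$\lfloor g^2/4\rfloor$ \cite{LO}, so its intersection with the Torelli locus
has negative expected dimension for $g\geq 9$. Nevertheless the upper bounds
that we know of in the literature grow linearly with $g$. The closest earlier
result is the following.

\begin{theorem}[Urbanik--Yang \cite{UY}]\label{UYthm}
For $g\geq 16$, the union over all primes of the positive dimensional
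components of the supersingular locus is not Zariski dense in the Torelli
locus over $\Z$. The complex fiber of its closure lies in finitely many proper
Shimura subvarieties of $\sA_g$.
\end{theorem}

This leaves open the size of the families which lie in proper Shimura
subvarieties. In this paper we bound all families, independently of the
genus. Let $k$ be an algebraic closure of $\mathbb F_p$.

\begin{theorem}[Theorem \ref{main}]\label{intromain}
There is an absolute constant $c_0$ with the following property. For each
$g\geq 2$ there is $p_0(g)$ such that, for $p>p_0(g)$, every irreducible
subvariety of $\sM_g\otimes k$ whose geometric generic Jacobian is isogenous
to an Abelian variety over $k$ has dimension at most $c_0$. In particular the
supersingular locus of $\sM_g\otimes k$ has dimension at most $c_0$.
\end{theorem}

By theorems of Grothendieck (see \cite{O1}, \cite{O2}), the hypothesis holds
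if the generic Jacobian is of CM type, and also if the geometric $\ell$-adic
monodromy is finite. The restriction on $p$ is necessary. Indeed the curves
$$
y^p-y=\sum_{i=0}^{h}a_ix^{p^i+1}
$$
are supersingular \cite{GV}, and for fixed $p$ their number of moduli tends to
infinity with $h$. Smoothness is necessary too, as one sees from chains of
curves of genus two. We do not compute $c_0$ or $p_0(g)$, and we do not decide
whether the supersingular locus is finite for large $g$ and $p>p_0(g)$.

Most of the work takes place in characteristic zero. We show that the Torelli
locus cannot fill much more than half of any Shimura subvariety.

\begin{theorem}[Theorem \ref{charzero}]\label{introzero}
Consider a family of smooth complex curves with $d$ moduli. Let
$N_1,\dots,N_r$ be the dimensions of the Hermitian domains of the $\Q$-simple
factors of its connected monodromy group. Then
$$
d\leq \sum_{i=1}^r\Big\lceil \frac{N_i}{2}\Big\rceil+c_0 .
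$$
\end{theorem}

The Coleman--Oort conjecture, for which a proof has been announced by
J. Chen \cite{Ch}, concerns the extreme case $d=\sum N_i$. We do not use it.

Several ideas in the proof come from earlier work. The use of functional
transcendence against supersingular families is due to \cite{UY}. The Ceresa
cycle was used to restrict families of Jacobians by Bardelli--Pirola \cite{BP},
Collino--Pirola \cite{CP} and Hain \cite{H2}. That Griffiths transversality
produces atypical intersections is the principle of \cite{BKU}.
Lemma \ref{identity} is a form of Hain's quadratic relation \cite{H1}, and
identities of this kind with contributions from nodes are used for Shimura
curves in \cite{Ch}. The length comparison in Lemma \ref{borel} is modeled on
dimension estimates for affine Deligne--Lusztig varieties (cf. \cite{He}).

The paper is arranged as follows. In section 2 we give a criterion for a
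component of the Ceresa normal function to be constant. In section 3 we use it
to construct quotient curves, and to restrict the factors of the monodromy
group. This leaves the balls and the quadrics, with their exterior power and
spin representations, which are treated in section 4. In section 5 we prove
Theorem \ref{introzero}, and in section 6 we pass to characteristic $p$.\\

\textbf{Notations and Conventions:} In sections 2--5, $f:X\to Y$ is a smooth
projective family of curves of genus $g\geq 2$ over a smooth irreducible
complex variety. We freely replace $Y$ by a smooth variety which is dominant
and generically finite over it. We put $V=R^1f_*\C$, with its rational
structure, its cup product $Q$ and its Hodge bundle $F$. The connected
algebraic monodromy group $G$ is semisimple and normal in the generic
Mumford--Tate group \cite{An}. We write its Lie algebra as a sum
$\fg=\bigoplus_{i\in\Sigma}\fg_i$ of $\Q$-simple ideals. The period map takes
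values in the Hermitian domain $D=\prod D_i$ of $G$, and induces a morphism to
an arithmetic quotient $S=\prod S_i$. The compact dual is $\check D$. For
$I\subset\Sigma$, let $N_I$ be the dimension of $D_I=\prod_{i\in I}D_i$, and
let $d_I$ be the generic rank of the period map to $D_I$. We put
$N=N_\Sigma$, $d=d_\Sigma$ and
$$
e(I)=d_I-\sum_{i\in I}\lceil N_i/2\rceil,\qquad e(Y)=e(\Sigma).
$$
By Torelli's theorem $d$ is the number of moduli. The functions $d_I$ and
$e(I)$ are submodular in $I$. An \emph{$I$-fiber} is a component of a very
general fiber of $Y\to\prod_{i\in I}S_i$. The same notations apply to families
of polarized Abelian varieties.

\section{Monodromy of the Ceresa Cycle and Loci of Constant Holomorphic Classes}

We call \emph{real factors} the simple ideals $\fh$ of $\fg_\C$ which
correspond to the irreducible factors $D_\fh$ of $D$, and we put
$N_\fh=\dim D_\fh$. Each real factor belongs to one $i\in\Sigma$. By Satake's
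classification (\cite{Sa}; \cite{D1}, 1.3 and 2.3) one has
$$
V=U\oplus\bigoplus_\fh V_\fh .
$$
Here all real factors kill $U$, whose Hodge decomposition is flat, and only
$\fh$ acts nontrivially on $V_\fh$. The possible irreducible $\fh$-summands
$A$ of $V_\fh$ are as follows, $\Lambda$ being the standard representation.
$$
\begin{array}{l|c|c|c}
\text{type}&N_\fh&A&c(A)\\ \hline
A(r,s),\ r\geq s\geq2&rs&\Lambda,\ \Lambda^*&s,\ r\\
C_n,\ n\geq 3&n(n+1)/2&\Lambda&n\\
D_n^{\mathbb H},\ n\geq5&n(n-1)/2&\Lambda&n-1\\
\text{ball},\ \mathfrak{sl}_n,\ n\geq 2&n-1&\wedge^a\Lambda&n-a\\
\text{quadric},\ \mathfrak{so}_{2n+1},\ n\geq2&2n-1&\text{spin}&n\\
\text{quadric},\ \mathfrak{so}_{2n},\ n\geq4&2n-2&\text{half spin}&n-1
\end{array}
$$
The weights of each $A$ form one orbit under the Weyl group.

To explain the last column, fix a very general point of $Y$ and a Cartan
subalgebra of $\bigoplus\fh$ preserving the Hodge decomposition there. Weight
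vectors are always taken in $F$ or in $\bar F$. The map
$\xi\mapsto\exp(\xi)F$ identifies $\fg^{-1,1}$ with an open subset of
$\check D$, and $v\in F$ lies in $\exp(\xi)F$ if and only if $\xi v=0$. We
define the \emph{cost} of a set of vectors of $F$ to be the codimension of its
annihilator in $\fg^{-1,1}$. Thus it is the number of conditions for these
vectors to stay holomorphic. The number $c(A)$ is the cost of one weight
vector of $A\cap F$. As $\bar A\simeq A^*$, the table gives
\begin{equation}\label{cost}
c(A)+c(\bar A)\leq N_\fh+1 .
\end{equation}

Map each fiber $X_y$ to its Jacobian by $j(x)=(2g-2)x-K_{X_y}$. The Ceresa
cycle $j_*X_y-[-1]_*j_*X_y$ defines a normal function, that is, an admissible
variation of mixed Hodge structure
$$
0\to\V\to\mathbb M\to\Z\to0,\qquad \V_\C=(\wedge^3V)^* .
$$
For this choice of $j$ it takes values in the primitive part, up to torsion
(see \cite{H3}). Locally let $\phi$ be the difference between an algebraic
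lift of $1$ to $F^0\mathbb M$ and a flat lift. Then $d\phi$ is an algebraic
$1$-form with values in $\V$. By Griffiths transversality it kills
$\wedge^3F$.

A flat frame of $V$ gives a local analytic section of the algebraic frame
bundle of de Rham cohomology. Its Zariski closure $P$ is a $G$-torsor over
$Y$. In the same way $V\oplus\mathbb M$ gives a torsor $P^+$. For an
irreducible analytic germ $T\subset Y$, let $Y_T$ be its Zariski closure. Let
$G_T$ be the connected monodromy group of $V$ on the smooth locus of $Y_T$, and
let $\V_T\subset\V_\C$ be the unipotent radical of that of $V\oplus\mathbb M$.

\begin{theorem}[Ax--Schanuel; \cite{BT}, Theorem 1.1, see also
\cite{BCFN}]\label{AS}
The Zariski closure of the flat lift of $T$ to $P$ has dimension at least
$\dim T+\dim G_T$. The closure of its flat lift to $P^+$ has dimension at
least $\dim T+\dim G_T+\dim\V_T$.
\end{theorem}

All germs below pass through a very general point of $Y$. Let $\Sigma_T$ be
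the set of $i$ such that $T\to D_i$ is not constant. By \cite{An} the
connected monodromy group of $V\oplus \mathbb M$ on $Y_T$ is normal in that on
$Y$. Together with the theorem of the fixed part this shows that
\begin{equation}\label{normal}
\operatorname{Lie}G_T=\bigoplus_{i\in\Sigma_T}\fg_i,\qquad
\fg\V_T\subset\V_T,\qquad \fg_i\V_Y\subset\V_T\ \ (i\in\Sigma_T).
\end{equation}
Let $\sN_T\subset\wedge^3V$ be the annihilator of $\V_T$, and put
$\sN=\sN_Y\subset\sN_T$. These subspaces are stable under $G(\C)$ and under
complex conjugation. By the theorem of the fixed part, the normal function on
$Y_T$ is locally constant modulo $\V_T$.

We call a holomorphic germ on $T$ \emph{$P$-algebraic} if it is the
restriction, to the flat lift of $T$, of a holomorphic germ on $P$ which is
algebraic over $\C(P)$. A \emph{slice} is an irreducible component of the zero
set of finitely many $P$-algebraic germs on $Y$. Let $T$ be a slice and let
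$Z\subset P$ be the Zariski closure of its lift. Near a general point of $T$
the variety $Z$ is smooth and meets the flat section exactly in $T$. There $T$
is a leaf of the algebraic foliation induced on $Z$, so derivatives along $T$
of $P$-algebraic germs are $P$-algebraic. Moreover $Z$ lies in the
$G_T$-torsor over $Y_T$, in which the flat section has codimension $\dim G_T$.
Hence
\begin{equation}\label{slice}
\dim Z\leq\dim T+\dim G_T .
\end{equation}

\begin{lemma}\label{vanishing}
Let $T$ be a slice and let $\beta\in\wedge^3V$ be a flat vector such that
$\phi(\beta)$ is $P$-algebraic on $T$. Then $\beta\in\sN_T$. If moreover
$\beta\in\fg_i\cdot\wedge^3V$ for some $i\in\Sigma_T$, then $\beta\in\sN$.
This applies in particular when $\beta$ lies in $\wedge^3F$ along $T$.
\end{lemma}
\begin{proof}
For $\gamma\in\sN_T$ the function $\phi(\gamma)$ is algebraic over $\C(Z)$,
since the torsor of $V\oplus\mathbb M/\V_T$ over $Y_T$ has the same dimension
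as that of $V$. If $\beta\notin\sN_T$, the components of $\phi$ therefore have
transcendence degree less than $\dim\V_T$ over $\C(Z)$. By \eqref{slice} this
contradicts Theorem \ref{AS}.

Under the second hypothesis, $\beta$ kills $\fg_i\V_Y$ by \eqref{normal}, and
it kills the $\fg_i$-invariants. So it kills $\V_Y$. Finally, if
$\beta\in\wedge^3F$ along $T$, then $\phi(\beta)$ is constant on $T$.
\end{proof}

\begin{corollary}\label{cheap}
Let $v_1,v_2,v_3\in F$ be weight vectors. Let $J$ be the set of $i$ such that
some $v_a$ lies in $V_\fh$ with $\fh$ belonging to $i$. If $J$ is empty, or if
the cost of $\{v_1,v_2,v_3\}$ is less than $d_J$, then
$v_1\wedge v_2\wedge v_3\in\sN$.
\end{corollary}
\begin{proof}
If $J$ is empty we take $T=Y$. Otherwise the locus where the $v_a$ stay in $F$
has a component $T$ with $\Sigma_T\cap J\neq\emptyset$. The Hodge grading
element of $\fh$ has positive eigenvalues on $V_\fh\cap F$. So
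$v_1\wedge v_2\wedge v_3$ has nonzero weight on each real factor involved, and
Lemma \ref{vanishing} applies.
\end{proof}

\section{Quotient Curves and the Factors of the Monodromy Group}

The next lemma converts constancy of components of the normal function into
a map between curves. Orthogonal complements are taken with respect to $Q$.

\begin{lemma}\label{quotient}
Let $T\subset Y$ be a germ of a smooth curve. Let $W\subset V$ be a flat
subspace of dimension $m\geq2$ which lies in $F$ along $T$. Suppose that
$\wedge^2W\wedge W^\perp\subset\sN_T$. Then $X$ maps onto a family of curves
$X'\to Y$ whose first cohomology contains $W$ and has constant Hodge structure
along $T$.
\end{lemma}
\begin{proof}
Let $t$ be a parameter on $T$. Represent each $\omega\in W$, linearly in
$\omega$, by a closed holomorphic form $\alpha$ on $X_T$. It is unique up to a
form $c(t)dt$. In local coordinates $\alpha=\omega+u\,dt$, and
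$$
\alpha\wedge\alpha'=dt\wedge\mu(\omega,\omega'),\qquad
\mu(\omega,\omega')=u\omega'-u'\omega\in H^0(X_t,K_{X_t}).
$$
By the formula of Collino--Pirola \cite{CP}, for $\tau\in W^\perp$ the
derivative of $\phi(\omega\wedge\omega'\wedge\tau)$ along $T$ is a nonzero
constant times $Q(\mu(\omega,\omega'),\tau)$. This function does not depend on
the lift to $F^0\mathbb M$, so it is constant by our hypothesis. Hence
$\mu(W,W)\subset W$.

We claim that the representatives can be chosen so that $\mu=0$. Such a choice
at a given $t$ is unique, because $m\geq2$. It therefore depends
holomorphically on $t$, and it suffices to find it for general $t$. Let
$\Gamma\subset\P(W^*)$ be the image of $X_t$.

Suppose first that $\deg\Gamma\geq m$, or that $m=2$. Take a general
$\omega_1\in W$ and consider the endomorphism $\Psi=\mu(\omega_1,\cdot)$ of
$W$. At a zero $x$ of $\omega_1$ one has $(\Psi\omega)(x)=u_1(x)\omega(x)$.
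So the points of the hyperplane section of $\Gamma$ defined by $\omega_1$ are
eigenvectors of the transpose of $\Psi$. Any $m-1$ of them are independent, by
the general position theorem. Hence $\Psi$ is a scalar on $W/\C\omega_1$, and
$\Psi\omega=l(\omega_1)\omega-l(\omega)\omega_1$ for a linear form $l$.
Replacing $u$ by $u-l(\omega)$ gives $\Psi=0$. Then $u/\omega$ is independent
of $\omega$, and $\mu=0$.

In the remaining case $\Gamma$ is a rational normal curve. We get a map
$x:X_T\to\P^1$ and a frame $\omega_a=x^a\omega_0$, $0\leq a<m$, of
$W\otimes\sO_T$. We use $(x,t)$ as coordinates. The trace of $\alpha_a$ to
$\P^1\times T$ is holomorphic, so the trace of $u_a$ depends only on $t$, and
we can normalize it to be zero. Now
$\mu(\omega_0,\omega_a)=(u_0x^a-u_a)\omega_0$ lies in $W$. So $u_0x^a-u_a$ is
a polynomial in $x$ with trace zero, and it vanishes. The claim follows.

By the Castelnuovo--de Franchis theorem for families over a disc \cite{GST},
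closed holomorphic forms with zero wedge products, independent on the fibers,
come from a map of $X_T$ onto a fixed curve. By de Franchis' finiteness
theorem, a map from a very general fiber of $f$ onto a curve of genus at least
two extends over a generically finite cover of $Y$.
\end{proof}

\begin{proposition}\label{rich}
Let $i\in\Sigma$ be such that $e(J)\geq6$ for all $J$ containing $i$. Then $i$
has at most two real factors, and they are balls or quadrics.
\end{proposition}
\begin{proof}
Suppose the contrary. We choose strongly orthogonal long noncompact roots in
real factors of $i$, as follows.

{\bf Case 1.} Some real factor $\fh$ of $i$ has type $A(r,s)$, $C_n$ or
$D_n^{\mathbb H}$. We take respectively one, two or one such roots of $\fh$.

{\bf Case 2.} Otherwise $i$ has at least three real factors, all balls or
quadrics. They have the same Dynkin type, hence the same dimension $m$. If
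$m\geq2$ we take a maximal set of such roots in one factor. If $m=1$ we take
the roots of two factors.

The corresponding copies of $\mathfrak{sl}_2$ give a decomposition
$V=W\oplus\bar W\oplus V_0$. Here $V_0$ is the space of invariants, and
$W\subset F$ is the space of weight one for the sum of the coroots. In all
cases $\dim W\geq2$ and $W^\perp=W\oplus V_0$. Put
$$
V_1=\{\tau\in V_0:\ \wedge^2W\wedge\tau\subset\sN\}.
$$
This space is stable under the centralizer of the $\mathfrak{sl}_2$'s. It is
also stable under conjugation, since the product of their Weyl elements
exchanges $W$ and $\bar W$ and fixes $V_0$.

In Case 1 the cost of $W$ is $r+s-1$, $2n-1$ or $2n-3$, and is at most
$N_\fh/2+2$. Up to conjugation and the action of the centralizer,
$V_0\cap V_\fh$ is generated by weight vectors which add $s-1$, $n-2$ or $n-3$
to this cost. The total is at most $N_\fh/2+5$. By \eqref{cost}, any other
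$V_{\fh'}$ is generated in the same sense by vectors of cost at most
$(N_{\fh'}+1)/2$, and $U$ is generated by vectors of cost zero.

In Case 2 the whole holomorphic part of the chosen factors has cost at most
$\max(m,2)$, while $N_i\geq3m$. For the other factors we use \eqref{cost}
again.

In both cases every triple consisting of two weight vectors of $W$ and one of
these generators has cost at most $N_J/2+5<d_J$. The same holds for triples
in $W$. By Corollary \ref{cheap} we get $V_1=V_0$ and
$\wedge^2W\wedge W^\perp\subset\sN$.

The cost of $W$ is less than $d_i$, so $W$ stays in $F$ along a germ of a curve
$T$ with $i\in\Sigma_T$. Lemma \ref{quotient} gives a rational subvariation
which contains $W$ and is constant along $T$. As $\fg_i$ is $\Q$-simple, it
acts faithfully on this subvariation. So $T\to D_i$ is constant, a
contradiction.
\end{proof}

Assume now that $e(J)\geq1$ for all nonempty $J$. If two sets with $e=1$ meet,
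their union has $e=1$ by submodularity. So the maximal sets with $e=1$ are
disjoint. These sets, and the singletons not contained in any of them, are
called \emph{blocks}. A set which meets two blocks has $e\geq2$.

\begin{proposition}\label{descent}
Assume $e(J)\geq1$ for all nonempty $J$. Let $I$ be a union of blocks with
$|I|\geq2$ and $d_I<d$. Then there is a family of curves of genus $g'$, with
$2\leq g'<g$, whose invariant $e$ equals $e(I')$ for some $I'\supset I$.
\end{proposition}
\begin{proof}
For each $i\in I$ choose a real factor $\fh_i$ and a full weight space
$W_i\subset V_{\fh_i}\cap F$, of weight $w_i$. Put $W=\bigoplus W_i$. It stays
in $F$ along an $I$-fiber $Y'$. We show that
$\beta=\omega\wedge\omega'\wedge\tau$ lies in $\sN_{Y'}$ whenever
$\omega\in W_i$, $\omega'\in W_{i'}$ and $\tau$ is a weight vector of
$W^\perp$. We are free to replace $\beta$ by its conjugate or by a translate
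under the Weyl group.

Suppose that $\tau\in V_\fh$, where $\fh$ belongs to some $i''\notin I$. Put
$J=\{i,i',i''\}$, so that $e(J)\geq2$. Both the triple and its conjugate can be
moved into $F$. By \eqref{cost}, one of them then has cost at most
$\sum_{a\in J}(N_a+1)/2$. Being an integer, this cost is at most
$\sum_{a\in J}\lceil N_a/2\rceil+1<d_J$. So $\beta\in\sN$ by
Corollary \ref{cheap}.

Suppose next that $\tau\in U$, or that its real factor belongs to an element
of $I$. Its weight differs from all the $-w_a$. Two weights of one $V_\fh$
which are not opposite can be moved by the Weyl group so that both occur in
$F$ or both in $\bar F$. This is clear for the first three rows of the table.
In the other rows the weights are sign vectors, which agree in some
coordinate, and we move that coordinate to the one defining $F$. Hence we may
assume that all three vectors lie in $F$. They stay there along $Y'$, and
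$\beta\in\sN_{Y'}$ by Lemma \ref{vanishing}.

As $d_I<d$, there is a germ of a curve in $Y'$ along which $X$ varies. Apply
Lemma \ref{quotient} to it. The family $X'$ has smaller genus, and we take for
$I'$ the set of factors acting nontrivially on its cohomology.
\end{proof}

\section{Upper Bound of the Number of Moduli for Products of Balls and Quadrics}

For exterior powers and spin representations one vector can already cost
$N_\fh/2$, so the argument of Proposition \ref{rich} breaks down. In this
section we prove the following.

\begin{theorem}\label{balls}
There is an absolute constant $N_0$ such that, if $D$ is a product of at most
six balls and quadrics and $N\geq N_0$, then $d<N/2$.
\end{theorem}

We need two lemmas. The first enlarges the range of Corollary \ref{cheap} by
using tangency in place of incidence. The second gives a numerical relation
among the remaining components of the normal function.

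Let $\fh$ be a ball or a quadric, so that $\check D_\fh\subset\P(\Lambda)$. At
a point $x$ the holomorphic part $F_xA$ of a summand $A$ is the kernel of
exterior, respectively Clifford, multiplication by $x$. For a linear space
$\P(K)\subset\check D_\fh$ put $A(K)=\bigcap_{x\in\P(K)}F_xA$. The
\emph{depth} of an irreducible submodule $L\subset A_1\otimes\dots\otimes A_r$
is the largest dimension of a $K$ for which $L$ meets $\bigotimes A_a(K)$
nontrivially. For a ball it is the length of the $r$-th column of the Young
diagram of $L$. For a quadric it is the number of entries of the highest
weight with absolute value $r/2$.

\begin{lemma}\label{tangency}
Let $\fh$ be a ball or a quadric with $N_\fh\geq100$. Let
$L\subset A_1\otimes\dots\otimes A_r$ have depth $h\geq16$, where
$1\leq r\leq3$ and the $A_a$ are summands of $V_\fh$. Let $\sigma$ be the wedge
product of $3-r$ flat vectors which are killed by $\fh$ and lie in $F$ along a
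slice $Y_1$. Suppose that the generic rank $m$ of $Y_1\to\check D_\fh$
satisfies
$$
m\geq32,\qquad 16(N_\fh+17-m-h)<m .
$$
Then $L\wedge\sigma\subset\sN$.
\end{lemma}
\begin{proof}
We work near a very general point of $Y_1$. Let $x\subset\Theta\subset\Lambda$
be the period point and the affine tangent space of the image of $Y_1$. Thus
$\dim\Theta=m+1$. For a quadric, $\Theta\subset x^\perp$ and the quadratic form
on $\Theta$ has constant rank.

Choose $0\neq\beta\in L\cap\bigotimes A_a(K)$ with $\dim K=h$. After moving
$K$ and $\beta$ by the group of $\fh$, we may assume $\dim K\cap\Theta\geq16$
at the chosen point. This is a determinantal condition of codimension at most
$\max\{0,16(N_\fh+17-m-h)\}$ on the image of $Y_1$. So it holds along a slice
$T\subset Y_1$ on which $x$ is not constant. By Lemma \ref{vanishing} and the
irreducibility of $L$, it suffices to show that $\phi(\beta\wedge\sigma)$ is
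$P$-algebraic on $T$.

This is clear if $x\subset K$ along $T$. Otherwise, near a general point of
$T$, we choose a $P$-algebraic family of subspaces
$$
x\subset H\subset\Theta,\qquad \dim H=17,\qquad \dim H\cap K=16 .
$$
For a quadric $H$ is isotropic. We extend $H$ to a neighborhood in $Y_1$,
keeping $x\subset H\subset\Theta$ and the isotropy. This is possible because
$(x\subset\Theta)$ with its quadratic form is locally trivial.

Use a $P$-algebraic map to the group of $\fh$ to make the flag $x\subset H$
constant, and fix a compatible splitting. In this moving frame the connection
matrix has values in $\fh$. Its part of Hodge degree $-1$ is the Higgs field
$\theta$, whose image contains $\fn=\operatorname{Hom}(x,H/x)$. We lift $\fn$
to $P$-algebraic vector fields on $Y_1$.

Under $\mathfrak{sl}(H)$ each $A_a$ is a sum of exterior powers of $H$, and its
holomorphic part consists of the multiples of $x$. We give
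$E=A_1\otimes\dots\otimes A_r$ two gradings. The \emph{level} is $r$ minus the
degree in $x$, and the \emph{defect} is $17r$ minus the degree in $H$. An
element of $\fh$ changes the defect by at most two, and $\fn$ preserves it.
Along $T$ the vector $\beta$ has defect at most three.

In defect at most $15$, every $\mathfrak{sl}(H)$-constituent of $E$ has a
Young diagram whose first two rows have length $r$. By Kostant's theorem
\cite{Ko}, its homology $H_0(\fn,\cdot)$ lies in level zero, and
$H_1(\fn,\cdot)$ lies in $\fn\otimes(\text{level zero})$. Writing $E_l$ for
the part of level $l$, we conclude that in defect at most $15$ and for
$l\geq1$ one has $E_l=\fn E_{l-1}$, and
\begin{equation}\label{koszul}
\wedge^2\fn\otimes E_{l-1}\to\fn\otimes E_l\to E_{l+1}
\end{equation}
is exact.

Regard $\eta=d\phi$ as a closed $1$-form with values in $E^*$, through
$s\mapsto s\wedge\sigma$. We claim that for $0\leq l\leq3$, after adding to
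$\eta$ the derivative of a $P$-algebraic section of $E^*$, it kills all vectors
of level $\leq l$ and defect $\leq15-4l$. For $l=0$ this is Griffiths
transversality. Assume that $\eta$ kills the vectors of level $\leq l-1$ and
defect $\leq b$, where $b\leq 15$. For $s\in E_{l-1}$ of defect $\leq b-2$,
differentiating $\eta(s)=0$ gives
\begin{equation}\label{symmetric}
\eta_\xi(\theta_\zeta s)=\eta_\zeta(\theta_\xi s)
\end{equation}
for all tangent vectors $\xi,\zeta$. By \eqref{koszul} there is a
$P$-algebraic $\psi\in E_{l+1}^*$ with $\eta_\xi(s')=\psi(\theta_\xi s')$ for
$\xi\in\fn$ and $s'\in E_l$ of defect $\leq b-2$. Replace $\eta$ by
$\eta+\nabla\psi$. This changes nothing in level $\leq l-1$, and makes these
$\eta_\xi(s')$ zero. Now take $\xi\in\fn$, an arbitrary $\zeta$, and $s$ of
defect $\leq b-4$ in \eqref{symmetric}. The left side vanishes, and the vectors
$\theta_\xi s$ span the part of $E_l$ of defect $\leq b-4$. This proves the
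claim.

For $l=3$ we obtain a $P$-algebraic $\psi$ such that
$\phi(\beta\wedge\sigma)+\psi(\beta)$ is constant on $T$.
\end{proof}

For the second lemma we identify $V^*$ with $V$, and $\wedge^2V$ with the
$Q$-self-adjoint endomorphisms of $V$. Let $\wedge^2_0V$ be the traceless
part, and let $\langle\ ,\ \rangle$ be the Hodge metric. Let $\nu$ be the
derivative of the real lift of the normal function. It is a $1$-form with
values in the primitive part of $\wedge^3V$, hence in $\wedge^2_0V\otimes V$,
and it is orthogonal to $\sN$. By transversality and reality, its $(1,0)$-part
has values of Hodge type $(1,2)$.

\begin{lemma}\label{identity}
Let $X\to B$ be a semi-stable family of curves of compact type over a smooth
projective curve, with $X$ smooth. For a node $z$ of a fiber, let
$\pi_z\in\wedge^2_0V$ be the traceless part of the projector onto the
cohomology of one side of $z$. Let $R$ be a flat real symmetric bilinear form
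of type $(0,0)$ on $\wedge^2V$. Suppose that its kernel contains the identity
and that its total antisymmetrization, as a form on $V^{\otimes 4}$, is zero.
Write $R(H,H')=\tr(\hat R(H)H')$ on $\wedge^2_0V$. Then for a constant $c>0$
$$
c\int_B\langle(\hat R\otimes1)\nu,\nu\rangle+
\sum_z\langle\hat R\pi_z,\pi_z\rangle=0 .
$$
\end{lemma}
\begin{proof}
The map $j$ extends to a morphism from $X$ to the Jacobian, which is an
Abelian scheme over $B$. Its derivative in flat real coordinates is a closed
$1$-form $\varepsilon$ on $X$ with values in $V$. The fiber integral of
$\varepsilon^3$ is a nonzero constant multiple of $\nu$. As $\varepsilon^4$
takes values in $\wedge^4V$, we have $R(\varepsilon^2,\varepsilon^2)=0$.

The traceless part of $\varepsilon^2$ has degree zero on the fibers. After
rescaling, its degree on one side of $z$ is $\pi_z$. Let $Z$ be a vertical
divisor with coefficients in $\wedge^2_0V$ which has the same degree on every
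component of every fiber. The coefficients of $Z$ on the two branches at $z$
differ by $\pm\pi_z$. So the square of $Z$ with respect to $R$ is
$-\sum_z\langle\hat R\pi_z,\pi_z\rangle$.

The difference between the traceless part of $\varepsilon^2$ and $Z$ is
orthogonal to $Z$, and lies in the first step of the Leray filtration. Its
square is computed from its image in $H^1(B,\wedge^2_0V\otimes V)$, which is a
real multiple of the class of $\nu$. There are two kinds of terms. Those with
coefficient of type $(1,1)$ in $\wedge_0^2V$ are primitive $(1,1)$-forms; they
have negative square, and the trace form is positive on their coefficients. The
others are forms of type $(2,0)+(0,2)$; they have positive square, and the
trace form is negative on their coefficients. So the square is
$-c\int_B\langle(\hat R\otimes1)\nu,\nu\rangle$ with $c>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balls}]
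{\bf Step 1: an extremal sequence.} Consider, for all genera, the irreducible
closed subvarieties $Z$ of the closed Torelli locus whose domain is a totally
geodesic subdomain of a product of at most six balls and quadrics. This class
is stable under passing to subvarieties. The domain of $Z$ has at most twelve
irreducible factors, and those of large dimension are balls or quadrics
\cite{Sa}. Let $\rho$ be the upper limit of $\dim Z/N(Z)$ as $N(Z)\to\infty$.
We assume $\rho\geq1/2$ and derive a contradiction.

Take a sequence of $Z$ with $N=N(Z)\to\infty$ and $\dim Z/N\to\rho$. Uniformly
for subvarieties $Z'\subset Z$ we have
\begin{equation}\label{extremal}
\dim Z'\leq\rho N(Z')+o(N).
\end{equation}
Pass to a subsequence on which all $N_i/N$ converge, and replace $Z$ by a fiber
over the factors for which the limit is zero. We may then assume that every
$N_\fh/N$ is bounded away from zero. Applying \eqref{extremal} to $I$-fibers
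and to divisors $\Delta\subset Z$, we obtain
\begin{equation}\label{ranks}
d_I\geq N_I/2-o(N),\qquad N(\Delta)\geq N-o(N).
\end{equation}
The generic member of $Z$ is a product of Jacobians. Choose a nonconstant
factor, and let $X\to Y$ be the corresponding family of curves over a
generically finite cover $Y$ of $Z$. Its real factors are among those of $Z$,
so its genus $g$ tends to infinity. From now on $V$ refers to this family.

{\bf Step 2: a Casimir operator.} Let $q\in\mathfrak{sp}(V)$ act by $+1$ on
$U^{1,0}$ and on the summands $\wedge^a\Lambda$ of balls with $a>n/2$. Let it
act by $-1$ on their conjugates and by $0$ on the other summands. Let
$\Omega_\fh\in\fh\otimes\fh$ be the Casimir tensor, normalized so that long
roots have square length two. Put
$$
\kappa=2\,q\otimes q+\sum_\fh\frac1n\Omega_\fh ,
$$
where $n$ is the parameter of $\fh$ in the table. The tensor $\kappa$ is flat,
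real and of type $(0,0)$. At each point it has the form $\sum X_a\otimes X_a$
with $X_a\in\mathfrak{sp}(V)$ Hermitian. For $r=2,3$, let $\kappa^{(r)}$ be the
operator on $V^{\otimes r}$ obtained by summing $\kappa$ over all pairs of
positions.

Decompose $V$ into irreducible summands under $\bigoplus\fh$, taking lines in
$U^{1,0}$ and $U^{0,1}$. The operator $\kappa^{(r)}$ is a scalar on each
irreducible constituent $L$ of a product $A_1\otimes\dots\otimes A_r$ of
summands. Call $L$ \emph{positive} if $q\geq0$ on every $A_a$ and if, for each
real factor $\fh$ involved, the $\fh$-part of $L$ has depth at least
$0.48N_\fh$. We claim that for large $N$
\begin{equation}\label{eigen}
\kappa^{(r)}\leq-1\ \text{ on }L,\ \text{ unless $L$ or $\bar L$ is positive.}
\end{equation}

On a product of two summands, $\Omega_\fh$ is at most the scalar product of
their highest weights, hence at most $n/4$. If $q$ takes both signs on the
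$A_a$, we get $\kappa^{(r)}\leq-2+3/4$. So we may assume that $q\geq0$ on all
$A_a$, and that some $\fh$-part has depth $h<0.48N_\fh$. At least two of the
$A_a$ then lie in $V_\fh$. The contribution of $\Omega_\fh$ is half the
difference between the Casimir value of this part and the sum of the Casimir
values of these $A_a$. For a quadric it equals $-\frac12(n-h)^2+O(n)$. For a
ball, let $m_a\geq n/2$ be the degrees of the exterior powers and let $c_a$ be
the column lengths of the Young diagram. The contribution is
$$
\tfrac12\sum(m_a-n/2)^2-\tfrac12\sum(c_a-n/2)^2+O(n).
$$
The sequence $(c_a)$ majorizes $(m_a)$. By convexity of
$t\mapsto\max(t-n/2,0)^2$, the contribution is at most
$-\frac12(n/2-h)^2+O(n)$. In both cases it tends to $-\infty$ after division by
$n$. The other terms of $\kappa^{(r)}$ are bounded above, and \eqref{eigen}
follows.

{\bf Step 3: positive constituents of $V^{\otimes3}$ map into $\sN$.} If no
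real factor is involved, this is Corollary \ref{cheap}. Otherwise let $\fh$ be
a factor containing as many of the $A_a$ as possible, and let $J\subset\Sigma$
be the set of factors involved. The remaining $A_a$ lie in $U$ or in distinct
real factors. Choose a weight vector of $F$ in each. Since $q\geq0$, a vector in
$V_{\fh'}$ costs at most $(N_{\fh'}+1)/2$. By \eqref{ranks} these vectors stay
in $F$ along a slice $Y_1$ whose image in $D_J$ has dimension at least
$N_\fh/2-o(N)$.

If the image of $Y_1$ in $D_\fh$ has the same dimension, then
Lemma \ref{tangency} applies, because $16\cdot0.02<1/2$. If it has smaller
dimension, a general fiber of $Y_1\to D_\fh$ is a slice $T$ with
$\Sigma_T\cap J\neq\emptyset$. A nonzero vector of $L$ stays in $F^{\otimes3}$
along $T$, and Lemma \ref{vanishing} applies. In both cases $L$ maps into
$\sN$, as $\sN$ is stable under $G(\C)$.

Thus $\nu$ is orthogonal to the positive constituents and their conjugates.
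The operator $\kappa^{(3)}$ is self-adjoint for $Q$ and for the Hodge metric,
and $\nu$ is alternating. So \eqref{eigen} gives
\begin{equation}\label{nu}
\langle(\kappa\otimes1)\nu,\nu\rangle\leq-\tfrac13|\nu|^2 .
\end{equation}

{\bf Step 4: a complete curve and its nodes.} Lift $Z$ to $S=\prod S_i$. The
proper boundary components of a ball or a quadric are points and discs. So the
Baily--Borel boundary of each $S_i$ has dimension at most twelve. Cut $Z$ by
thirteen general hyperplane sections from the compactification of each $S_i$,
and then by general ample divisors. Since all $d_i$ tend to infinity, we obtain
a complete curve in $S$ through a general point of $Z$, along which $X$ varies.
It meets the locus where the polarized Jacobian of $X$ decomposes only at
general points of divisors $\Delta\subset Z$. A finite cover $B$ carries a
family as in Lemma \ref{identity}.

Let $z$ be a node over a point of $\Delta$. The decomposition of a principally
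polarized Abelian variety into indecomposable factors is unique. So $\pi_z$ is
invariant under the connected monodromy group of $\Delta$. Hence it lies in
$F^1(V\otimes V)$ at every point of the compact dual
$\check D(\Delta)\subset\check D$.

A positive constituent of $V^{\otimes2}$ is spanned by translates of its
highest weight vector. Each translate lies in $F\otimes F$ as soon as
$x_\fh\in\P(K_\fh)$ for the factors involved, where the $K_\fh$ are certain
subspaces of dimension at least $0.48N_\fh$. By \eqref{ranks},
$\check D(\Delta)$ is a closed subvariety of codimension $o(N)$ in the product
of the projective spaces $\P(\Lambda)$. So it contains a point satisfying
these conditions. It follows that $\pi_z$ is orthogonal to the positive
constituents, and to their conjugates since it is real. By \eqref{eigen},
\begin{equation}\label{node}
\langle\kappa\pi_z,\pi_z\rangle\leq-|\pi_z|^2 .
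\end{equation}

{\bf Step 5: conclusion.} Put $C=\sum X_a^2$ and
$$
C'=\frac1{g+1}\Big(C-\frac{\tr C}{4g+2}\Big).
$$
Define a symmetric bilinear form on $\wedge^2V$ by
$$
R(H,H)=\sum_a\tr(X_aHX_aH)-\tr(C'H)\tr H-\tr(C'H^2).
$$
The first sum has zero antisymmetrization, because the forms
$Q(X_a\cdot,\cdot)$ are symmetric. A direct computation shows the same for
$(\tr H)^2+\tr H^2$. The last two terms of $R$ are obtained from this
expression by differentiating with respect to $Q$, so they share the property.
The identity lies in the kernel of $R$, because $C=(g+1)C'+\frac12\tr C'$. So
Lemma \ref{identity} applies.

As a Hermitian form on $\wedge_0^2V$ one has
$\hat R=-\kappa-\frac12(C'\otimes1+1\otimes C')$. The operator $C$ is
nonnegative. It is at most $2$ on $U$, at most $2+2\min(a,n-a)$ on
$\wedge^a\Lambda$, and at most $n$ on a spin representation. The dimension of
each summand is at most $2g$, so $C'\leq C/(g+1)=o(1)$. Now \eqref{nu},
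\eqref{node} and Lemma \ref{identity} show that for large $N$ there are no
nodes and $\nu=0$ on $B$. But for a smooth family of genus $g\geq3$, the
integral $\int_B|\nu|^2$ is a positive multiple of the degree of the Hodge
bundle \cite{HR}. This degree is positive since $X$ varies along $B$, a
contradiction.
\end{proof}

\section{Upper Bound of the Number of Moduli in Characteristic Zero}

We now remove all assumptions on the monodromy group.

\begin{theorem}\label{charzero}
Put $c_1=\max(6,N_0)$ and $c_0=6c_1$. Every family of smooth complex curves
satisfies $e(Y)\leq c_0$.
\end{theorem}
\begin{proof}
Take a family with $e(Y)>c_0$, first with $g$ minimal and then with $d$
minimal. Since $36<d\leq3g-3$, we have $g\geq8$. By \eqref{normal} a $J$-fiber
has invariant at least $e(Y)-e(J)$. So $e(J)\geq1$ for all nonempty $J$, and
blocks are defined.

Let $\mathcal I$ be the set of maximal subsets $I\subset\Sigma$ with
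$e(I)<e(Y)$. Fix $I\in\mathcal I$ and put $M=\Sigma\setminus I$. Every
$I'\supsetneq I$ has $e(I')\geq e(Y)>e(I)$. Hence the factors of an $I$-fiber
are exactly the elements of $M$, and its number of moduli satisfies
\begin{equation}\label{fiber}
d-d_I>N_M/2 .
\end{equation}
If $J$ meets $I$ and $e(J)=1$, then $e(I\cup J)\leq e(I)$ by submodularity, so
$J\subset I$. Thus $I$ and $M$ are unions of blocks.

We claim that $I$ can be chosen so that $|M|\leq3$ and $e(J)\geq c_1$ for
every $J$ meeting $M$. Granting this, Proposition \ref{rich} shows that $D_M$
is a product of at most six balls and quadrics. Also $N_M\geq e(M)\geq N_0$. So
\eqref{fiber} contradicts Theorem \ref{balls}.

Suppose first that $\mathcal I=\{\emptyset\}$. Then $e(J)\geq e(Y)$ for all
nonempty $J$, and all blocks are singletons. If $|\Sigma|\geq4$, the two
smallest factors form a set $J$ with $d_J\leq N/2<d$, and
Proposition \ref{descent} contradicts the minimality of $g$. So the claim
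holds.

Suppose next that all members of $\mathcal I$ are nonempty. If $M$ contained
two blocks, one of them, say $J$, would have $N_J\leq N_M/2$. Then
$d_{I\cup J}<d$ by \eqref{fiber}, and Proposition \ref{descent} again
contradicts the minimality of $g$. So each $M$ is a block, and distinct
members of $\mathcal I$ have disjoint complements.

We bound their number. Let $2g_M$ be the sum of the dimensions of the $V_\fh$
with $\fh$ belonging to $M$. Take a curve in an $I$-fiber along which $X$
varies, and a semi-stable model over a finite cover of its completion. The
Hodge bundle $E^{1,0}$ is the sum of a bundle of rank $g_M$ and a unitary
bundle of degree zero. Xiao's inequality (\cite{Xi}; see the proof of
Theorem 2.1 in \cite{LSZ}) and Noether's formula give
$$
(2g-2)\mu_{max}(E^{1,0})\leq K_f^2\leq12\deg E^{1,0}\leq
12g_M\,\mu_{max}(E^{1,0}),
$$
where $K_f$ is the relative canonical class. So $g_M\geq(g-1)/6$. As
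$\sum g_M\leq g$ and $g\geq8$, we get $|\mathcal I|\leq6$.

For each $M$ choose $J_M\supset M$ with $e(J_M)$ minimal. The union of the
$J_M$ lies in no member of $\mathcal I$. Hence
$$
6c_1<e(Y)\leq e\Big(\bigcup J_M\Big)\leq\sum e(J_M),
$$
and $e(J_M)>c_1$ for some $M$. This block has $e(M)>1$, so it is a singleton.
The claim follows.
\end{proof}

\section{Horizontal Borel Subalgebras and Upper Bound of the Supersingular Locus}

The passage to characteristic $p$ works for arbitrary families of Abelian
varieties. Call an irreducible subvariety $Z$ of a family over $k$
\emph{isogeny constant} if its geometric generic fiber is isogenous to an
Abelian variety over $k$.

\begin{theorem}\label{transfer}
Let $\sM$ be a scheme of finite type over $\Z$ with a quasi-finite morphism to
$\sA_g$. Suppose that $e(Y)\leq c$ for every irreducible subvariety
$Y\subset\sM_\C$. Then for all but finitely many $p$, the isogeny constant
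subvarieties of $\sM\otimes k$ have dimension at most $c$.
\end{theorem}

We begin with some preparation. Let $\sY$ be smooth over a localization of the
ring of integers of a number field, with connected complex fiber $Y$. Let it
carry a principally polarized Abelian scheme with connected monodromy group.
The orthogonal projectors $\operatorname{End}V\to\fg_i$ are flat Hodge
tensors. By Deligne \cite{D2} their de Rham realizations are defined over a
number field. After enlarging the field and shrinking $\sY$, they cut out
subbundles $\fg_{i,dR}$ of the endomorphisms of de Rham cohomology. We may
assume that these are Lie algebras of semisimple group schemes, and that their
Hodge filtrations are split by cocharacters. By Blasius--Wintenberger
\cite{Bl}, the de Rham component of a Hodge tensor on an Abelian variety over a
number field is fixed by the crystalline Frobenius at primes of good reduction.
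Being horizontal, the projectors therefore commute with Frobenius on all of
$\sY\otimes k$.

\begin{lemma}\label{borel}
Let $p$ be large and let $Z\subset\sY\otimes k$ be isogeny constant. Let $K$ be
a separable closure of $k(Z)$. Then $\fg_{i,dR}\otimes K$ has a Borel
subalgebra $\mathfrak b$ which is stable under the Gauss--Manin connection of
$Z$ and satisfies
$$
\dim\mathfrak b/(\mathfrak b\cap F^0)\leq N_i/2 .
$$
\end{lemma}
\begin{proof}
Let $\sO$ be a Cohen ring of $K$ with a lift $\sigma$ of Frobenius, and lift
the $K$-point of $\sY$ to $\sO$. Let $M=M^1\oplus M^0$ be the de Rham
cohomology over $\sO$, with its split Hodge filtration. The crystalline
Frobenius $\Phi$ maps $\sigma^*(M^1\oplus pM^0)$ onto $pM$. Put
$$
\fl=\fg_{i,dR}\otimes\sO=\fl^{-1}\oplus\fl^0\oplus\fl^1,\qquad
\fl'=p\fl^{-1}\oplus\fl^0\oplus p^{-1}\fl^1 .
$$
Conjugation by Frobenius, again written $\Phi$, maps $\sigma^*\fl'$ onto $\fl$.

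The isogeny to a constant Abelian variety is defined over $K$. So $M[1/p]$ is
spanned by its horizontal sections, and
$\fl[1/p]=\mathfrak a\otimes\sO[1/p]$ for a semisimple Lie algebra
$\mathfrak a$ of horizontal sections over $W(k)[1/p]$. The map $\Phi$ is a
semilinear automorphism of $\mathfrak a$. By Steinberg's theorem $\mathfrak a$
is quasi-split. It splits over $\sO[1/p]$, in which $W(k)[1/p]$ is
algebraically closed, so it is split.

Consider the Lie algebras of the Iwahori subgroups of the adjoint group of
$\mathfrak a$, and extend them to $\sO$-lattices $\fI$. These lattices are
stable under the connection and are permuted by $\Phi$. Put
$$
\ell(\fI,\fl)=\operatorname{length}\ \fI/(\fI\cap\fl),
$$
and choose $\fI$ so that $\ell(\Phi\fI,\fl)$ is minimal. Then
\begin{equation}\label{length}
\ell(\fI,\fl')=\ell(\Phi\fI,\fl)\leq\ell(\fI,\fl).
\end{equation}

The Hodge cocharacter is minuscule. So $\fl$ and $\fl'$ define points in the
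closure of one alcove of the building over $\sO[1/p]$. Some apartment contains
this alcove and that of $\fI$ \cite{Ti}. In a corresponding basis of root
vectors $v_\alpha$, the three lattices have the same Cartan part, and their
$\alpha$-parts are generated by
$$
v_\alpha\ \text{ for }\fl,\qquad p^{n_\alpha}v_\alpha\ \text{ for }\fl',\qquad
p^{m_\alpha}v_\alpha\ \text{ for }\fI .
$$
Here $n_\alpha=-n_{-\alpha}\in\{0,\pm1\}$ and $m_\alpha+m_{-\alpha}=1$. The
image of $\fl'\cap\fl$ in $\fl/p\fl$ is $F^0$. So the $N_i$ vectors $v_\alpha$
with $n_\alpha=1$ give a basis of the quotient by $F^0$. The image
$\mathfrak b$ of $\fI\cap\fl$ is a horizontal Borel subalgebra, whose roots are
those with $m_\alpha\leq0$.

A pair $\pm\alpha$ with $n_\alpha=1$ contributes $1$, $0$ or $-1$ to
$\ell(\fI,\fl')-\ell(\fI,\fl)$, according as $m_\alpha\leq0$, $m_\alpha=1$ or
$m_\alpha\geq2$. The other pairs contribute nothing. By \eqref{length}, at
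most half of the roots with $n_\alpha=1$ have $m_\alpha\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Suppose that there are isogeny constant subvarieties $Z_p$ of dimension $>c$
for infinitely many $p$. Let $\sY\subset\sM$ be a minimal reduced closed
subscheme containing infinitely many of them, and discard the others. Then
$\sY$ is irreducible, it dominates $\operatorname{Spec}\Z$, and every infinite
set of the $Z_p$ is dense in it. We may therefore shrink $\sY$ and pass to
\'etale covers, so that the preparation above applies.

Let $\mathcal B\to\sY$ be the scheme of Borel subalgebras
$\bigoplus\mathfrak b_i$ of $\bigoplus\fg_{i,dR}$. The connection defines an
integrable horizontal distribution $\mathcal H$ on it. By Lemma \ref{borel},
each $Z_p$ lifts generically to a subvariety $Z_p'\subset\mathcal B\otimes k$
which is tangent to $\mathcal H$ and lies in the closed locus
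\begin{equation}\label{schubert}
\dim\mathfrak b_i/(\mathfrak b_i\cap F^0)\leq\lfloor N_i/2\rfloor
\quad\text{for all }i .
\end{equation}
Let $\mathcal B'$ be a minimal reduced closed subscheme containing infinitely
many $Z'_p$. It lies in this locus and dominates $\sY$. On a dense open subset
it is smooth over $\Z$, and $T_{\mathcal B'}\cap\mathcal H$ has constant rank.
This subset meets some $Z'_p$, so the rank exceeds $c$.

We now apply the Frobenius integrability theorem on $\mathcal B'_\C$, at a point
over a very general point of $Y$. We obtain a germ $T\subset Y$ of dimension
$>c$, and flat Borel subalgebras satisfying \eqref{schubert} along $T$. The
left side of \eqref{schubert} is the dimension of the orbit of the period point
under the Borel subgroup. There are finitely many such orbits. So $T$ maps into
an algebraic subset of $\check D_i$ of codimension at least
$\lceil N_i/2\rceil$, for each $i$. By \eqref{normal}, the Zariski closure of
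the lift of $T$ to $P$ has dimension at most
$$
\dim Y_T+\dim G_T-\sum_{i\in\Sigma_T}\lceil N_i/2\rceil=\dim G_T+e(Y_T).
$$
The first assertion of Theorem \ref{AS}, which holds for any polarized
integral variation of Hodge structure, gives $\dim T\leq e(Y_T)\leq c$. This is
a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $g\geq2$. For all but finitely many $p$, every isogeny constant subvariety
of $\sM_g\otimes k$ has dimension at most $c_0$. In particular, so does the
supersingular locus.
\end{theorem}
\begin{proof}
Apply Theorem \ref{transfer} to the moduli scheme of smooth curves with level
three structure. Its hypothesis holds with $c=c_0$ by Theorem \ref{charzero}.
Over an algebraically closed field, a supersingular Abelian variety is
isogenous to a power of a supersingular elliptic curve over $k$ \cite{O2}. So
each component of the supersingular locus is isogeny constant.
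\end{proof}

\begin{thebibliography}{BCFN}
\bibitem[An]{An} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and
the theorem of the fixed part, Compositio Math. 82 (1992).
\bibitem[BT]{BT} B. Bakker, J. Tsimerman, Functional transcendence of periods
and the geometric Andr\'e--Grothendieck period conjecture, arXiv:2208.05182.
\bibitem[BKU]{BKU} G. Baldi, B. Klingler, E. Ullmo, On the distribution of the
Hodge locus, Invent. Math. 235 (2024).
\bibitem[BP]{BP} F. Bardelli, G. P. Pirola, Curves of genus $g$ lying on a
$g$-dimensional Jacobian variety, Invent. Math. 95 (1989).
\bibitem[Bl]{Bl} D. Blasius, A $p$-adic property of Hodge classes on Abelian
varieties, Proc. Sympos. Pure Math. 55, Part 2 (1994).
\bibitem[BCFN]{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag, J. Nagloo, A
differential approach to Ax--Schanuel, I, arXiv:2102.03384.
\bibitem[Ch]{Ch} J. Chen, On the Coleman--Oort conjecture, arXiv:2612.29287.
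\bibitem[CP]{CP} A. Collino, G. P. Pirola, The Griffiths infinitesimal
invariant for a curve in its Jacobian, Duke Math. J. 78 (1995).
\bibitem[D1]{D1} P. Deligne, Vari\'et\'es de Shimura, Proc. Sympos. Pure Math.
33, Part 2 (1979).
\bibitem[D2]{D2} P. Deligne, Hodge cycles on Abelian varieties, Lecture Notes
in Math. 900 (1982).
\bibitem[FG]{FG} C. Faber, G. van der Geer, Complete subvarieties of moduli
spaces and the Prym map, J. Reine Angew. Math. 573 (2004).
\bibitem[GV]{GV} G. van der Geer, M. van der Vlugt, Reed--Muller codes and
supersingular curves I, Compositio Math. 84 (1992).
\bibitem[GST]{GST} V. Gonz\'alez-Alonso, L. Stoppino, S. Torelli, On the rank
of the flat unitary summand of the Hodge bundle, Trans. Amer. Math. Soc. 372
(2019).
\bibitem[H1]{H1} R. Hain, Infinitesimal presentations of the Torelli groups,
J. Amer. Math. Soc. 10 (1997).
\bibitem[H2]{H2} R. Hain, Locally symmetric families of curves and Jacobians,
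in Moduli of Curves and Abelian Varieties, Vieweg (1999).
\bibitem[H3]{H3} R. Hain, Normal functions and the geometry of moduli spaces of
curves, in Handbook of Moduli I (2013).
\bibitem[HR]{HR} R. Hain, D. Reed, Geometric proofs of some results of Morita,
J. Algebraic Geom. 10 (2001).
\bibitem[He]{He} X. He, Geometric and homological properties of affine
Deligne--Lusztig varieties, Ann. of Math. 179 (2014).
\bibitem[Ko]{Ko} B. Kostant, Lie algebra cohomology and the generalized
Borel--Weil theorem, Ann. of Math. 74 (1961).
\bibitem[LO]{LO} K.-Z. Li, F. Oort, Moduli of Supersingular Abelian Varieties,
Lecture Notes in Math. 1680 (1998).
\bibitem[LSZ]{LSZ} J. Lu, M. Sheng, K. Zuo, An Arakelov inequality in
characteristic $p$ and upper bound of $p$-rank zero locus, arXiv preprint
(2008).
\bibitem[Mo]{Mo} L. Moret-Bailly, Familles de courbes et de vari\'et\'es
ab\'eliennes sur $\P^1$, Ast\'erisque 86 (1981).
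\bibitem[O1]{O1} F. Oort, The isogeny class of a CM-type Abelian variety is
defined over a finite extension of the prime field, J. Pure Appl. Algebra 3
(1973).
\bibitem[O2]{O2} F. Oort, Subvarieties of moduli spaces, Invent. Math. 24
(1974).
\bibitem[O3]{O3} F. Oort, Hyperelliptic supersingular curves, in Arithmetic
Algebraic Geometry, Progr. Math. 89 (1991).
\bibitem[Sa]{Sa} I. Satake, Algebraic Structures of Symmetric Domains,
Princeton Univ. Press (1980).
\bibitem[Ti]{Ti} J. Tits, Reductive groups over local fields, Proc. Sympos.
Pure Math. 33, Part 1 (1979).
\bibitem[UY]{UY} D. Urbanik, Z. Yang, Special loci in the moduli of curves,
arXiv:2610.08382.
\bibitem[Xi]{Xi} G. Xiao, Fibered algebraic surfaces with low slope, Math. Ann.
276 (1987).
\end{thebibliography}
\end{document}
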